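\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\def\F{\mathcal F}
\def\G{\mathcal G}
\def\Lc{\mathcal L}
\def\Z{\mathbf Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\db{\bar d}
\def\tv{d_{\mathrm{TV}}}

\begin{document}
\title{Strongly mixing Markov fields in the plane are Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
D.~Ornstein asked whether a finite-valued stationary process which is
strongly mixing in the sense of Rosenblatt must be isomorphic to a
Bernoulli shift. The same question can be asked for random fields. It is
not trivial for Markov fields, since these can have the $K$-property
without being Bernoulli.

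We show that the answer is positive for Markov fields on $\Z^2$. No mixing
rate is required, and no positivity, monotonicity or uniqueness assumption
is made on the conditional probabilities. More precisely, a mixing planar
Markov field is Bernoulli unless its strong mixing coefficient takes the
largest possible value, $1/4$, at every distance.

The proof rests on a criterion which holds for all ergodic finite-valued
fields on $\Z^d$: such a field is Bernoulli as soon as large cubes are
nearly independent of what lies at distance $c$ times their side, for one
constant $c$, however large. We do not settle the question for non-Markov
fields, nor for Markov fields in dimension $d\ge3$.
\end{abstract}

\noindent\textbf{keywords:} strong mixing, Markov random fields, Bernoulli
shifts, maximal correlation.

\section*{Introduction}

The strong mixing condition goes back to M.~Rosenblatt~\cite{Rosenblatt},
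who used it to prove a central limit theorem. It measures the dependence
between two $\sigma$-fields $\F$ and $\G$ by
$$\alpha(\F,\G)=\sup_{E\in\F,\ E'\in\G}\big|\P[E\cap E']-\P[E]\P[E']\big|
\in[0,1/4].$$
We also use the maximal correlation $\rho(\F,\G)$, that is, the norm of
$\E[\,\cdot\,|\G]$ acting on the centred variables of $L^2(\F)$. One has
$\alpha\le\rho\le1$.

Throughout, $X=(X_t)_{t\in\Z^d}$ is a stationary field with values in a
finite set $A$, and $\mu$ is its law. For $S\subset\Z^d$, we write $X_S$
for the restriction of $X$ to $S$, and $\F_S=\sigma(X_S)$. Distances in
$\Z^d$ refer to the supremum norm. Set
$$\alpha^*(n)=\sup\alpha(\F_S,\F_T),\qquad \rho^*(n)=\sup\rho(\F_S,\F_T),$$
where $S$ and $T$ range over all sets at distance at least $n$ from each
other. The field is \emph{strongly mixing} if $\alpha^*(n)\to0$.
R.~Bradley~\cite{Bradley93} proved that this is equivalent to
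$\rho^*(n)\to0$. The word \emph{mixing}, used alone, has its usual and much
weaker ergodic-theoretic meaning. The field is \emph{Bernoulli} if the
shift action on $(A^{\Z^d},\mu)$ is isomorphic to that of an i.i.d.\ field.

In dimension one, N.~Friedman and D.~Ornstein~\cite{FO} showed that
absolute regularity implies the Bernoulli property. Ornstein then asked
whether strong mixing between past and future is enough. This is Question~4
in Bradley's survey~\cite{Bradley05}, where it is listed as open even under
the assumption $\rho^*(n)\to0$. The positive results recorded there, due to
Martin and to Strittmatter, require a fast mixing rate. For fields, absolute
regularity between arbitrary sets is of little help, since it forces finite
dependence~\cite{Bradley89}.

The field $X$ is \emph{Markov} if for some integer $r\ge1$ and every finite
$\Lambda\subset\Z^d$, the variables $X_\Lambda$ and $X_{\Lambda^c}$ are
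independent conditionally on $X_{\partial\Lambda}$, where
$$\partial\Lambda=\{t\notin\Lambda:\ \mathrm{dist}(t,\Lambda)\le r\}.$$
This class contains the stationary Gibbs measures of all finite-range
interactions, with or without hard constraints.

Mixing Markov chains on a finite set are Bernoulli, but Markov fields behave
differently. F.~den Hollander and J.~Steif~\cite{dHS} proved that a Markov
field with the $K$-property has a trivial full tail, and
C.~Hoffman~\cite{Hoffman} constructed such a field which is not Bernoulli.
Thus Ornstein's question has a real content in this class:
\begin{center}
must a strongly mixing Markov field be Bernoulli?
\end{center}

The sufficient conditions known for fields are of another nature. R.~Burton
and J.~Steif~\cite{BS} assume independence in total variation across shells
of arbitrarily small relative width. J.-R.~Chazottes, S.~Gallo and
D.~Takahashi~\cite{CGT} assume Gaussian concentration. In the plane,
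F.~Martinelli, E.~Olivieri and R.~Schonmann~\cite{MOS} obtain strong
conclusions from a decay of influences which is uniform over the boundary
conditions. By contrast, strong mixing involves the single measure $\mu$,
and it controls events one at a time, without any rate.

\subsection*{Main results and organization of the paper}

Section~\ref{planar} deals with Markov fields. Section~\ref{criterion} is
independent of it and establishes the criterion on which it relies. The
classical facts that we use are gathered in an annex.

For $\ell\ge1$ and $n\ge0$, set
$$C_\ell=\{0,\ldots,\ell-1\}^d,\qquad
C_{\ell,n}=\{-n,\ldots,\ell+n-1\}^d,\qquad
\G_{\ell,n}=\F_{\Z^d\setminus C_{\ell,n}},$$
and call $\mu_\ell$ the law of $X_{C_\ell}$. Note that $C_{\ell,n}$ is a
translate of $C_{\ell+2n}$. Define
$$\rho_\Box(n)=\sup_{\ell\ge1}\rho(\F_{C_\ell},\G_{\ell,n})\le\rho^*(n).$$

\paragraph{The case of planar Markov fields}
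Our main result answers the question above when $d=2$.

\begin{theo}\label{main}
Let $X$ be a finite-valued stationary Markov field on $\Z^2$. Each of the
following statements implies the next one.
\begin{itemize}
\item[(a)] $X$ is strongly mixing.
\item[(b)] $X$ is mixing and $\alpha^*(g)<1/4$ for some $g\ge1$.
\item[(c)] $\rho_\Box(g)<1$ for some $g\ge1$.
\item[(d)] There exist $K,\kappa>0$ such that for all $\ell\ge1$ and $n\ge0$,
$$\alpha(\F_{C_\ell},\G_{\ell,n})\le\exp(K\ell-\kappa n)\qquad(\star).$$
\item[(e)] $X$ is Bernoulli.
\end{itemize}
\end{theo}

Two consequences of the Markov property are used, and both hold in every
dimension. The first one produces a mixing rate.

\begin{prop}\label{submult}
If $X$ is Markov with range $r$, then for all $n,n'\ge0$,
$$\rho_\Box(n+r+n')\le\rho_\Box(n)\,\rho_\Box(n').$$
\end{prop}

The second one bounds the average influence of the outside on a cube,
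namely
$$\gamma(\ell,n)=
\E\Big[\db\big(\Lc(X_{C_\ell}|\G_{\ell,n}),\mu_\ell\big)\Big].$$
Here $\Lc$ denotes a conditional law, and $\db$ is the transport distance
for the proportion of sites at which two configurations differ.

\begin{prop}\label{boundary}
If $X$ is Markov with range $r$, then for all $\ell\ge1$ and $n\ge r$,
$$\gamma(\ell,n)\le
|A|^{|\partial C_\ell|}\,\alpha(\F_{C_{\ell,r}},\G_{\ell,n}).$$
\end{prop}

In the plane, $|\partial C_\ell|$ grows linearly in $\ell$. These
propositions therefore show that $\gamma(\ell,c\ell)\to0$ when the constant
$c$ is large. The one-dimensional nature of planar boundaries is also the
reason behind the results of~\cite{MOS}.

\paragraph{Improving on a criterion of Burton and Steif}
The quite weak Bernoulli condition of~\cite{BS} asks for asymptotic
independence at distance $c\ell$ for \emph{every} $c>0$, so that the shells
left out occupy a negligible volume. Here $c$ is large, and the shells
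occupy almost all the space. We show that this does not matter.

\begin{theo}\label{linear distance}
Let $X$ be any finite-valued ergodic stationary field on $\Z^d$, $d\ge1$. If
$$\liminf_{\ell\to\infty}\gamma(\ell,c\ell)=0$$
for some integer $c\ge1$, then $X$ is Bernoulli.
\end{theo}

Theorem~\ref{main} is only a partial answer to Ornstein's question. It uses
both the Markov property and the dimension $2$, and
subsection~\ref{limits} shows where the argument stops when $d\ge3$.

\section{The case of planar Markov fields}\label{planar}

In this section, $X$ is a Markov field with range $r$.

\subsection{Proof of proposition~\ref{submult}}

Let $f$ be a centred $\F_{C_\ell}$-measurable variable, and set
$f_1=\E[f|\G_{\ell,n}]$. Then $f_1$ is centred and
$\|f_1\|_2\le\rho_\Box(n)\|f\|_2$.

By the Markov property applied to $\Lambda=C_{\ell,n}$, the variable $f_1$
is a function of $X_{\partial\Lambda}$. Hence it is measurable with respect
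to the cube $C_{\ell,n+r}$. Since $\G_{\ell,n+r+n'}\subset\G_{\ell,n}$,
stationarity gives
$$\big\|\E[f|\G_{\ell,n+r+n'}]\big\|_2
=\big\|\E[f_1|\G_{\ell,n+r+n'}]\big\|_2
\le\rho_\Box(n')\|f_1\|_2.$$
The result follows by taking the supremum over $f$ and $\ell$.

\subsection{Proof of proposition~\ref{boundary}}

Set $U=X_{\partial C_\ell}$ and $\G=\G_{\ell,n}$. For each value $u$ taken
by $U$ with positive probability, let $\pi_u$ be the law of $X_{C_\ell}$
given $U=u$. Since $\sigma(U)\vee\G\subset\F_{\Z^d\setminus C_\ell}$, the
Markov property yields
$$\Lc(X_{C_\ell}|\G)=\sum_u\P[U=u|\G]\,\pi_u,
\qquad\mu_\ell=\sum_u\P[U=u]\,\pi_u.$$
As $\db$ is bounded by the total variation distance,
$$\gamma(\ell,n)\le\frac12\sum_u\E\big|\P[U=u|\G]-\P[U=u]\big|.$$

Fix $u$, and consider the events $E=[U=u]$ and
$E'=\big[\P[E|\G]>\P[E]\big]$. Then $E\in\F_{C_{\ell,r}}$, $E'\in\G$, and
$$\frac12\,\E\big|\P[E|\G]-\P[E]\big|=\P[E\cap E']-\P[E]\P[E']
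\le\alpha(\F_{C_{\ell,r}},\G).$$
The sum over $u$ has at most $|A|^{|\partial C_\ell|}$ terms, which
completes the proof.

\subsection{Proof of theorem~\ref{main}}

We now take $d=2$. The implication (a) $\Rightarrow$ (b) is clear, since
cylinder events generate the $\sigma$-field of $X$.

{\bf Proof that (b) implies (c):} by lemma~\ref{arcsine} in the annex,
$$\rho_\Box(g)\le\rho^*(g)\le\sin\big(2\pi\alpha^*(g)\big)<1.$$

{\bf Proof that (c) implies (d):} choose $\lambda\in\,]0,1[$ such that
$\rho_\Box(g)\le\lambda$. The function $\rho_\Box$ is non-increasing, so
proposition~\ref{submult} gives, for every $n\ge0$,
$$\alpha(\F_{C_\ell},\G_{\ell,n})\le\rho_\Box(n)
\le\lambda^{\lfloor n/(g+r)\rfloor}\le\lambda^{-1}\lambda^{n/(g+r)}.$$
Thus $(\star)$ holds with $K=-\ln\lambda$ and $\kappa=K/(g+r)$.

{\bf Proof that (d) implies (e):} letting $n\to\infty$ in $(\star)$ for each
fixed $\ell$ shows that $X$ is mixing, hence ergodic. One has
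$$|\partial C_\ell|=(\ell+2r)^2-\ell^2=4r(\ell+r).$$
Choose an integer $c$ such that $\kappa c>K+4r\ln|A|$. For $\ell\ge r$,
apply proposition~\ref{boundary}, and then $(\star)$ to a cube of side
$\ell+2r$ with a margin $c\ell-r$. One gets
$$\gamma(\ell,c\ell)\le
\exp\big(4r(\ell+r)\ln|A|+K(\ell+2r)-\kappa(c\ell-r)\big).$$
The right-hand side tends to $0$ as $\ell\to\infty$, so $X$ is Bernoulli by
theorem~\ref{linear distance}.

\subsection{Some consequences, and the limits of the method}\label{limits}

Since $\alpha\le1/4$ and $\rho\le1$, theorem~\ref{main} can be read as a
dichotomy.

\begin{coro}
If a mixing Markov field on $\Z^2$ is not Bernoulli, then $\alpha^*(n)=1/4$
and $\rho_\Box(n)=1$ for every $n\ge1$.
\end{coro}

The same proof applies on $\Z^d$, $d\ge3$, if $(\star)$ is replaced by
$$\alpha(\F_{C_\ell},\G_{\ell,n})\le\exp(K\ell^{d-1}-\kappa n^{d-1}),$$
because $|\partial C_\ell|$ is of order $\ell^{d-1}$. But
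proposition~\ref{submult} only provides a rate $e^{-\kappa n}$. With this
rate, proposition~\ref{boundary} requires $n$ to be of order $\ell^{d-1}$,
and theorem~\ref{linear distance} no longer applies. We do not know whether
strongly mixing Markov fields are Bernoulli when $d\ge3$.

\section{Improving on a criterion of Burton and Steif}\label{criterion}

In this section, $X$ is any finite-valued stationary field on $\Z^d$. We
denote by $H$ the entropy, by $D$ the relative entropy and by $h$ the
entropy of $X$ per site. Set
$$e_\ell=\ell^{-d}H(\mu_\ell)-h,$$
so that $e_\ell\ge0$ and $e_\ell\to0$.

Let us first describe the argument informally. Call $\delta$ the largest
$\db$-distance that can be created between two laws on a very large cube by
conditioning on a negligible amount of information per site. Cut this cube
into smaller cubes, still large, and couple the two laws on one small cube
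after another.

Begin with a sparse family of small cubes, occupying a fixed proportion $p$
of the volume. The hypothesis allows us to match these almost perfectly.
On each remaining cube, the information already revealed is negligible per
site, so the cost is at most about $\delta$. Hence $\delta\le(1-p)\delta$,
and $\delta=0$.

\subsection{Measuring the lack of extremality}

The next definition is a two-sided variant of the notion of extremality,
for which we refer to~\cite{Thouvenot}. All the random probability measures
that it involves take finitely many values.

\begin{defi}
Let $\eta\ge0$. A random probability measure $\nu$ on $A^{C_\ell}$ is
$\eta$-admissible if
$$\E[\nu]=\mu_\ell\quad\text{and}\quad
\E[D(\nu\|\mu_\ell)]\le\eta\,\ell^d.$$
We denote by $\Delta(\ell,\eta)$ the supremum of $\E[\db(\nu,\nu')]$ over
all pairs $(\nu,\nu')$ of $\eta$-admissible random measures defined on a
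common probability space, and we set
$$\delta=\inf_{\eta>0}\ \limsup_{\ell\to\infty}\Delta(\ell,\eta)\in[0,1].$$
\end{defi}

Clearly, $\Delta(\ell,\eta)$ is non-decreasing in $\eta$. It matters that
$\nu$ and $\nu'$ may be coupled arbitrarily. Comparing each of them with
$\mu_\ell$ would cost a factor $2$, which the gain $1-p$ could not
compensate.

We use repeatedly the following identity: if $\xi$ is a random probability
measure on a finite set and $\E[\xi]=\pi$, then
\begin{equation}\label{information}
\E[D(\xi\|\pi)]=H(\pi)-\E[H(\xi)].
\end{equation}

\subsection{Coupling cube after cube}

The following construction is classical; see K.~Marton~\cite{Marton}. Let
$n$ be a multiple of $\ell$, and enumerate in any order the $N=(n/\ell)^d$
translates $B_1,\ldots,B_N$ of $C_\ell$ which tile $C_n$. We identify each
$A^{B_i}$ with $A^{C_\ell}$. Given a law $\theta$ on $A^{C_n}$ and a
configuration $y$ in its support, call $\theta^i(y)$ the conditional law
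under $\theta$ of the restriction to $B_i$, given that the restriction to
$B_1\cup\cdots\cup B_{i-1}$ agrees with $y$.

\begin{lemm}\label{sequential}
Any two laws $\theta$ and $\theta'$ on $A^{C_n}$ have a coupling $(Y,Y')$
such that
$$\db(\theta,\theta')\le
\frac1N\sum_{i=1}^N\E\big[\db\big(\theta^i(Y),\theta'^{\,i}(Y')\big)\big].$$
\end{lemm}

\begin{proof}[Proof of lemma~\ref{sequential}]
Once $Y$ and $Y'$ are known on $B_1\cup\cdots\cup B_{i-1}$, so are
$\theta^i(Y)$ and $\theta'^{\,i}(Y')$. Draw $(Y_{B_i},Y'_{B_i})$ from a
$\db$-optimal coupling of these two laws. Then $Y$ and $Y'$ have laws
$\theta$ and $\theta'$, and the right-hand side is the expected proportion
of sites where they differ.
\end{proof}

If $Y$ has law $\theta$, and if $\theta$ is absolutely continuous with
respect to $\pi$, the chain rules read
\begin{equation}\label{chain}
\sum_{i=1}^N\E[H(\theta^i(Y))]=H(\theta),\qquad
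\sum_{i=1}^N\E\big[D\big(\theta^i(Y)\|\pi^i(Y)\big)\big]=D(\theta\|\pi).
\end{equation}

\subsection{Starting with a sparse family of cubes}

Fix an integer $c\ge1$ and set $p=(c+1)^{-d}$.

\begin{lemm}\label{contraction}
If $n$ is a multiple of $(c+1)\ell$, then for every $\eta>0$,
$$\Delta(n,\eta)\le
2p\Big(\gamma(\ell,c\ell)+\sqrt{\frac{\eta\,\ell^d}{2p}}\Big)
+(1-p)\,\Delta\Big(\ell,\frac{e_\ell+\eta}{1-p}\Big).$$
\end{lemm}

\begin{proof}[Proof of lemma~\ref{contraction}]
Among the $N$ cubes tiling $C_n$, call \emph{sparse} those of the form
$t+C_\ell$ with $t\in(c+1)\ell\,\Z^d$. There are $pN$ of them, and we
enumerate them first. If $t+C_\ell$ is sparse, all the other sparse cubes
lie outside $t+C_{\ell,c\ell}$.

Let $(\nu,\nu')$ be a pair of $\eta$-admissible random measures on
$A^{C_n}$. Conditionally on $(\nu,\nu')$, draw $(Y,Y')$ from the coupling
given by lemma~\ref{sequential}. Set
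$$\xi_i=\nu^i(Y),\qquad\xi'_i=\nu'^{\,i}(Y'),\qquad\pi_i=\mu_n^i(Y).$$
Then
\begin{equation}\label{sum}
\E[\db(\nu,\nu')]\le\frac1N\sum_{i=1}^N\E[\db(\xi_i,\xi'_i)].
\end{equation}
Since $\E[\nu]=\mu_n$, the unconditional law of $Y$ is $\mu_n$. Moreover,
$\xi_i$ is a conditional law of $Y_{B_i}$, so $\E[\xi_i]=\mu_\ell$. The same
holds for $Y'$ and $\xi'_i$.

{\bf The sparse cubes.}
Let $i\le pN$. As $Y$ has law $\mu_n$, the random measure $\pi_i$ is
distributed as $\Lc(X_{B_i}|\F_{B_1\cup\cdots\cup B_{i-1}})$. Write
$B_i=t+C_\ell$. The conditioning $\sigma$-field is contained in the
translate of $\G_{\ell,c\ell}$ by $t$. Since $\db(\cdot,\mu_\ell)$ is convex,
the conditional Jensen inequality and stationarity give
$$\E[\db(\pi_i,\mu_\ell)]\le\gamma(\ell,c\ell).$$
On the other hand, by~\eqref{chain},
$$\sum_{i\le pN}\E[D(\xi_i\|\pi_i)]\le\E[D(\nu\|\mu_n)]\le\eta N\ell^d.$$
Pinsker's inequality and the concavity of the square root yield
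$$\frac1{pN}\sum_{i\le pN}\E[\db(\xi_i,\pi_i)]
\le\sqrt{\frac{\eta\,\ell^d}{2p}}.$$
The same bounds hold on the side of $\nu'$. By the triangle inequality
through $\mu_\ell$,
\begin{equation}\label{sparse}
\frac1N\sum_{i\le pN}\E[\db(\xi_i,\xi'_i)]\le
2p\Big(\gamma(\ell,c\ell)+\sqrt{\frac{\eta\,\ell^d}{2p}}\Big).
\end{equation}

{\bf The other cubes.}
Using~\eqref{information}, \eqref{chain} and $H(\mu_n)\ge hn^d$, one gets
\begin{eqnarray*}
\sum_{i=1}^N\E[D(\xi_i\|\mu_\ell)]
&=&NH(\mu_\ell)-\E[H(\nu)]\\
&=&NH(\mu_\ell)-H(\mu_n)+\E[D(\nu\|\mu_n)]\\
&\le&N\ell^d(e_\ell+\eta).
\end{eqnarray*}
Let $J$ be uniform on $\{pN+1,\ldots,N\}$ and independent of everything
else. Then $\E[\xi_J]=\mu_\ell$. Since the terms of the last sum are
non-negative, $\xi_J$ is $(e_\ell+\eta)/(1-p)$-admissible, and so is
$\xi'_J$. Therefore
\begin{equation}\label{others}
\frac1N\sum_{i>pN}\E[\db(\xi_i,\xi'_i)]=(1-p)\,\E[\db(\xi_J,\xi'_J)]
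\le(1-p)\,\Delta\Big(\ell,\frac{e_\ell+\eta}{1-p}\Big).
\end{equation}
The lemma follows from~\eqref{sum}, \eqref{sparse} and~\eqref{others}.
\end{proof}

The proportion $p$ disappears in the limit.

\begin{prop}\label{delta bound}
For every integer $c\ge1$, one has
$\delta\le2\liminf_{\ell\to\infty}\gamma(\ell,c\ell)$.
\end{prop}

\begin{proof}[Proof of proposition~\ref{delta bound}]
Fix $\ell$ and $\eta>0$. For large $n$, let $n'$ be the largest multiple of
$(c+1)\ell$ not exceeding $n$, so that $(n/n')^d\le2$. Taking marginals does
not increase the relative entropy. Hence the marginal on $C_{n'}$ of an
$\eta$-admissible measure on $A^{C_n}$ is $2\eta$-admissible. Any coupling of
two marginals extends to a coupling of the full laws, so
$$\Delta(n,\eta)\le\Delta(n',2\eta)+1-(n'/n)^d.$$
Letting $n\to\infty$ and using lemma~\ref{contraction}, we obtain
$$\delta\le2p\Big(\gamma(\ell,c\ell)+\sqrt{\frac{\eta\,\ell^d}{p}}\Big)
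+(1-p)\,\Delta\Big(\ell,\frac{e_\ell+2\eta}{1-p}\Big).$$

Now fix $\eta_0>0$. For all large $\ell$, one has $e_\ell<(1-p)\eta_0$. For
such an $\ell$, letting $\eta\to0$ gives
$$\delta\le2p\,\gamma(\ell,c\ell)+(1-p)\,\Delta(\ell,\eta_0).$$
Let $\ell\to\infty$ along a sequence which achieves the lower limit of
$\gamma(\ell,c\ell)$, and then let $\eta_0\to0$. One gets
$$\delta\le2p\liminf_{\ell\to\infty}\gamma(\ell,c\ell)+(1-p)\delta.$$
Since $p>0$, the result follows.
\end{proof}

\subsection{Proof of theorem~\ref{linear distance}}

By proposition~\ref{delta bound}, $\delta=0$. According to
theorem~\ref{Ornstein} in the annex, it remains to check that $\mu$ is
finitely determined. This step follows the usual passage from extremality to
finite determination.

Fix $\varepsilon>0$. Choose $\eta>0$ and then $\ell$ such that
$$\Delta(\ell,3\eta)<\varepsilon\quad\text{and}\quad e_\ell<\eta.$$
Let $\theta$ be a stationary law on $A^{\Z^d}$, with marginals $\theta_n$ on
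the cubes $C_n$. Assume that its entropy per site satisfies
$h(\theta)>h-\eta$, and that
$$\tv(\theta_\ell,\mu_\ell)<\varepsilon,\qquad
H(\theta_\ell)<H(\mu_\ell)+\eta\,\ell^d.$$
The last two conditions define a weak neighbourhood of $\mu$.

Let $n$ be a multiple of $\ell$, and let $(Y,Y')$ be the coupling of
$\theta_n$ and $\mu_n$ given by lemma~\ref{sequential}. Take $J$ uniform on
$\{1,\ldots,N\}$ and independent of $(Y,Y')$, and set $\xi=\theta_n^J(Y)$,
$\xi'=\mu_n^J(Y')$. Then
$$\db(\theta_n,\mu_n)\le\E[\db(\xi,\xi')],\qquad
\E[\xi]=\theta_\ell,\qquad\E[\xi']=\mu_\ell.$$
By~\eqref{information} and~\eqref{chain},
\begin{eqnarray*}
\E[D(\xi'\|\mu_\ell)]&=&H(\mu_\ell)-H(\mu_n)/N\ \le\ e_\ell\,\ell^d
\ \le\ 3\eta\,\ell^d,\\
\E[D(\xi\|\theta_\ell)]&=&H(\theta_\ell)-H(\theta_n)/N
\ \le\ H(\theta_\ell)-h(\theta)\ell^d\ \le\ 3\eta\,\ell^d.
\end{eqnarray*}
Thus $\xi'$ is $3\eta$-admissible, whereas the mean of $\xi$ needs a small
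correction.

A maximal coupling of $\theta_\ell$ and $\mu_\ell$ provides a Markov kernel
$M$ on $A^{C_\ell}$ such that
$$\theta_\ell M=\mu_\ell,\qquad
\sum_x\theta_\ell(x)\big(1-M(x,x)\big)=\tv(\theta_\ell,\mu_\ell).$$
The random measure $\xi M$ has mean $\mu_\ell$, and
$D(\xi M\|\mu_\ell)\le D(\xi\|\theta_\ell)$. Hence $\xi M$ is
$3\eta$-admissible. Moreover,
$$\E[\db(\xi,\xi M)]\le\E\Big[\sum_x\xi(x)\big(1-M(x,x)\big)\Big]
<\varepsilon.$$
Therefore
$$\db(\theta_n,\mu_n)\le\E[\db(\xi,\xi M)]+\E[\db(\xi M,\xi')]
\le\varepsilon+\Delta(\ell,3\eta)<2\varepsilon.$$
This holds for every multiple $n$ of $\ell$, so
$\db(\theta,\mu)\le2\varepsilon$. Thus $\mu$ is finitely determined, and $X$
is Bernoulli.

\section{Annex: some basic facts on Bernoulli and mixing fields}

\subsection{Entropy and the distance $\db$}

The entropy per site of a stationary law $\theta$ on $A^{\Z^d}$ is
$$h(\theta)=\lim_{n}n^{-d}H(\theta_n)=\inf_{n}n^{-d}H(\theta_n).$$

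Given two laws $\pi$ and $\pi'$ on $A^\Lambda$, with $\Lambda$ finite, set
$$\db(\pi,\pi')=\min\frac1{|\Lambda|}\sum_{t\in\Lambda}\P[Y_t\ne Y'_t],$$
where the minimum runs over all couplings $(Y,Y')$ of $\pi$ and $\pi'$. This
distance is convex in each argument. With natural logarithms, Pinsker's
inequality gives
$$\db(\pi,\pi')\le\tv(\pi,\pi')\le\sqrt{D(\pi\|\pi')/2}.$$

For stationary laws, $\db(\theta,\mu)$ is the minimum of $\P[Y_0\ne Y'_0]$
over the stationary couplings. One has
$\db(\theta,\mu)\le\liminf_n\db(\theta_n,\mu_n)$. To see this, average the
translates of optimal couplings on $C_n$ and take a weak limit.

\subsection{Finitely determined fields}

\begin{defi}
A stationary law $\mu$ on $A^{\Z^d}$ is finitely determined if for every
$\varepsilon>0$, there exist $\eta>0$ and a weak neighbourhood $V$ of $\mu$
such that $\db(\theta,\mu)<\varepsilon$ for every stationary law
$\theta\in V$ with $h(\theta)>h(\mu)-\eta$.
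\end{defi}

The next theorem is the only deep result that we use.

\begin{theo}\label{Ornstein}
{\bf (Ornstein and Weiss~\cite{OW})}
An ergodic stationary field on $\Z^d$ with values in a finite set is
Bernoulli if and only if its law is finitely determined.
\end{theo}

Constant fields count as Bernoulli here. The statement can be found in this
form in~\cite[Section~2.2]{Austin}.

\subsection{From $\alpha^*$ to $\rho^*$}

The next lemma and the idea of its proof are due to
Bradley~\cite{Bradley93}. We give the argument in the form that we need.

\begin{lemm}\label{arcsine}
If $X$ is mixing, then $\rho^*(n)\le\sin(2\pi\alpha^*(n))$ for every
$n\ge1$.
\end{lemm}

\begin{proof}[Proof of lemma~\ref{arcsine}]
By martingale convergence, finite sets suffice in the definition of
$\rho^*(n)$. Let $S$ and $T$ be finite sets at distance at least $n$. Let
$f$ and $g$ be centred variables with variance $1$, measurable with respect
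to $\F_S$ and $\F_T$, and assume that $s=\E[fg]\ge0$.

Fix $k\ge1$. Since $X$ is mixing and finite-valued, one can choose
successively $t_1,\ldots,t_k\in\Z^d$ with the following properties.
\begin{itemize}
\item The sets $t_j+(S\cup T)$ are at distance at least $n$ from each other.
\item The joint law of the corresponding translates $(f_j,g_j)$ of $(f,g)$
is within $1/k$, in total variation, of the law of $k$ independent copies of
$(f,g)$.
\end{itemize}
The variables $U_k=k^{-1/2}\sum_jf_j$ and $V_k=k^{-1/2}\sum_jg_j$ depend on
two sets of sites at distance at least $n$. As $k\to\infty$, the pair
$(U_k,V_k)$ converges in law to a pair $(U,V)$ of jointly Gaussian standard
variables with correlation $s$. Hence
$$\alpha^*(n)\ge\P[U>0\ ;\ V>0]-\frac14=\frac{\arcsin s}{2\pi}.$$
Since $2\pi\alpha^*(n)\le\pi/2$, this gives $s\le\sin(2\pi\alpha^*(n))$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Austin}
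T.~Austin,
\emph{Bernoullicity of unique equilibrium measures and differentiability of
the pressure}, arXiv:2611.37709 (2026).

\bibitem{Bradley89}
R.~C.~Bradley,
\emph{A caution on mixing conditions for random fields},
Statist. Probab. Lett. {\bf 8} (1989), 489--491.

\bibitem{Bradley93}
R.~C.~Bradley,
\emph{Equivalent mixing conditions for random fields},
Ann. Probab. {\bf 21} (1993), 1921--1926.

\bibitem{Bradley05}
R.~C.~Bradley,
\emph{Basic properties of strong mixing conditions. A survey and some open
questions}, Probab. Surv. {\bf 2} (2005), 107--144.

\bibitem{BS}
R.~Burton and J.~E.~Steif,
\emph{Quite weak Bernoulli with exponential rate and percolation for random
fields}, Stochastic Process. Appl. {\bf 58} (1995), 35--55.

\bibitem{CGT}
J.-R.~Chazottes, S.~Gallo and D.~Takahashi,
\emph{Finitary coding and Gaussian concentration for random fields},
arXiv:2602.14618 (2026).

\bibitem{FO}
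N.~A.~Friedman and D.~S.~Ornstein,
\emph{On isomorphism of weak Bernoulli transformations},
Adv. Math. {\bf 5} (1970), 365--394.

\bibitem{Hoffman}
C.~Hoffman,
\emph{A Markov random field which is $K$ but not Bernoulli},
Israel J. Math. {\bf 112} (1999), 249--269.

\bibitem{dHS}
F.~den Hollander and J.~E.~Steif,
\emph{On $K$-automorphisms, Bernoulli shifts and Markov random fields},
Ergodic Theory Dynam. Systems {\bf 17} (1997), 405--415.

\bibitem{MOS}
F.~Martinelli, E.~Olivieri and R.~H.~Schonmann,
\emph{For 2-D lattice spin systems weak mixing implies strong mixing},
Comm. Math. Phys. {\bf 165} (1994), 33--47.

\bibitem{Marton}
K.~Marton,
\emph{Bounding $\db$-distance by informational divergence: a method to prove
measure concentration}, Ann. Probab. {\bf 24} (1996), 857--866.

\bibitem{OW}
D.~S.~Ornstein and B.~Weiss,
\emph{Entropy and isomorphism theorems for actions of amenable groups},
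J. Analyse Math. {\bf 48} (1987), 1--141.

\bibitem{Rosenblatt}
M.~Rosenblatt,
\emph{A central limit theorem and a strong mixing condition},
Proc. Nat. Acad. Sci. U.S.A. {\bf 42} (1956), 43--47.

\bibitem{Thouvenot}
J.-P.~Thouvenot,
\emph{Entropy, isomorphism and equivalence in ergodic theory},
in Handbook of Dynamical Systems, vol.~1A, North-Holland, 2002, 205--238.

\end{thebibliography}

\end{document}
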